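\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\FY}{\mathfrak{Y}}
\newcommand{\FZ}{\mathfrak{Z}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fs}{\mathfrak{s}}
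\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Tan}{\mathrm{T}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\hc}{\mathrm{h}_{\mathrm c}}
\newcommand{\real}{\mathsf{R}}
\newcommand{\cms}{/\!\!/}
\newcommand{\tw}[1]{\langle #1\rangle}

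\title{Motivic purity and integrality for symplectic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a motivic decomposition theorem for the good moduli space map of any derived stack with self-dual cotangent complex, in particular of any $0$-shifted symplectic stack. It implies the motivic form of Halpern-Leistner's purity conjecture: when the good moduli space is proper, the motive with compact support of the stack is a direct sum of Chow motives. The same holds for semistable principal Higgs bundles for any reductive group. The BPS sheaves and the intersection complex of the good moduli space lift to relative Chow motives, and cohomological integrality lifts to motives. For the Hamiltonian reduction of a symplectic representation, Chow groups and Borel--Moore homology coincide. The proofs combine the Springer resolution with a generic stability condition. The same method extends the Hodge-theoretic purity theorem to Hamiltonian reductions of singular symplectic varieties.
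\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The moduli stacks of semistable sheaves on a K3 surface, of Higgs bundles on a curve and of local systems on a Riemann surface are $0$-shifted symplectic. In general they are neither smooth nor separated. Halpern-Leistner nevertheless conjectured that a stack of this kind has pure Borel--Moore homology as soon as its good moduli space is proper \cite[Conjecture 4.4]{HLa}. Davison proved this for stacks of objects in $2$-Calabi--Yau categories \cite{Dav}. Hennecart \cite{Hen} obtained the general case from a cohomological integrality theorem, which expresses the homology in terms of BPS sheaves; see also \cite{BDIKP,HK}.

Purity should have a geometric cause: the homology of the stack should be cut out of smooth projective varieties by algebraic correspondences. Likewise, the BPS sheaves should be motives, so that integrality governs algebraic cycles as well as cohomology. The existing proofs do not give this, because they extract the BPS sheaves by means of the perverse $t$-structure, whose motivic counterpart is conjectural. Already for a proper morphism from a smooth variety, the motivic decomposition theorem is a conjecture of Corti and Hanamura \cite{CH}.

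In this paper we prove these motivic statements for all stacks with self-dual cotangent complex, affine diagonal and a good moduli space. We also show that purity survives when the symplectic variety that is being reduced is itself singular.

\subsection{Main results}
We call \emph{self-dual stack} a derived $1$-Artin stack $\FM$ of finite type over $\BC$ such that $\mathbb{L}_{\FM}\cong\mathbb{L}_{\FM}^{\vee}$, whose classical truncation has affine diagonal and a good moduli space $\pi\colon\FM\to\CM$. We write $\DM(-)$ for rational motives, $\tw{n}$ for the twist $(n)[2n]$ and $\hc(-)$ for the motive with compact support.

\subsubsection{The motivic decomposition theorem}

\begin{theorem}\label{theorem:main}
Let $\FM$ be a self-dual stack. There is an isomorphism
\[
 \pi_!\Q_{\FM}\cong\bigoplus_{k}\CI(Z_k,\CL_k)\tw{n_k}
\]
in $\DM(\CM)$ with the following properties.
\begin{enumerate}
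\item The $Z_k$ belong to a finite set of irreducible closed subspaces of $\CM$, and $\CL_k$ is an irreducible local system with finite monodromy on a smooth dense open subset of $Z_k$. For each $n$, only finitely many $k$ satisfy $n_k\leq n$.
\item The motive $\CI(Z_k,\CL_k)$ is constructible, with Betti realization $\IC(Z_k,\CL_k)[-\dim Z_k]$.
\item For any proper morphism $h\colon\CM\to B$ to a variety, $h_*\CI(Z_k,\CL_k)$ is a Chow motive over $B$.
\item For each irreducible component $Z$ of $\CM$, the pair $(Z,\Q)$ occurs among the $(Z_k,\CL_k)$.
\end{enumerate}
\end{theorem}

The first consequence is the motivic form of Halpern-Leistner's conjecture.

\begin{corollary}\label{corollary:HL}
Let $\FM$ be either a self-dual stack with proper good moduli space, or the stack of semistable $G$-Higgs bundles of fixed degree on a smooth projective curve, with $G$ connected reductive. Then $\hc(\FM)$ is a countable direct sum of Chow motives. Moreover, the intersection cohomology of $\CM$ is the realization of a Chow motive.
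\end{corollary}

One motivation for the conjecture was Kirwan surjectivity. We obtain it for motives, and hence for all higher Chow groups.

\begin{corollary}\label{corollary:Kirwan}
Let $f\colon\FX\to B$ be a morphism from a stack of finite type with affine stabilizers to a variety. Let $\FM\subset\FX$ be an open substack which is the truncation of a self-dual stack, with $\CM$ proper over $B$. Then $f_!\Q_{\FX}\cong f_!\Q_{\FM}\oplus f_!\Q_{\FX\smallsetminus\FM}$. In particular, the restrictions $\Chow_n(\FX,j)\to\Chow_n(\FM,j)$ are surjective for all $n$ and $j$.
\end{corollary}

\subsubsection{Motivic integrality}\label{subsubsection:integrality}
Let $\FM$ be a $0$-shifted symplectic stack of finite type satisfying the standing assumptions of \cite{HK}: affine diagonal, a good moduli space, quasi-compact graded points and global equivariant parameters. The last two are automatic for quotient stacks. After Verdier duality, the integrality theorem of \cite{HK} is an isomorphism of complexes of sheaves
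\begin{equation}\label{equation:integrality}
 \pi_!\Q_{\FM}\cong\bigoplus_{\alpha}\bigl((g_{\alpha})_*\BPS_{\alpha}\otimes\HO^*_{\mathrm c}(\pt/T_{\alpha})\otimes\varepsilon_{\alpha}\bigr)^{\Gamma_{\alpha}}.
\end{equation}
The sum runs over the finitely many special faces $\alpha$. Each of them comes with a $0$-shifted symplectic stack of graded points $\pi_{\alpha}\colon\FM_{\alpha}\to\CM_{\alpha}$, a finite map $g_{\alpha}\colon\CM_{\alpha}\to\CM$, a torus $T_{\alpha}$, a finite group $\Gamma_{\alpha}$ and a sign character $\varepsilon_{\alpha}$. We absorb the shifts into $\BPS_{\alpha}$. It is thus an even shift of a direct summand of $(\pi_{\alpha})_!\Q$, concentrated in one perverse degree.

\begin{theorem}\label{theorem:integrality}
Each $\BPS_{\alpha}$ is the realization of a motive $\BPS_{\alpha}^{\mathrm{mot}}$, which is a finite sum of motives $\CI(Z,\CL)\tw{n}$ as in Theorem~\ref{theorem:main}. The action of $\Gamma_{\alpha}$ lifts to $(g_{\alpha})_*\BPS^{\mathrm{mot}}_{\alpha}$, and in $\DM(\CM)$ we have
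\[
 \pi_!\Q_{\FM}\cong\bigoplus_{\alpha}\bigl((g_{\alpha})_*\BPS^{\mathrm{mot}}_{\alpha}\otimes\hc(\pt/T_{\alpha})\otimes\varepsilon_{\alpha}\bigr)^{\Gamma_{\alpha}}.
\]
\end{theorem}

The summands in Theorems~\ref{theorem:main} and \ref{theorem:integrality} are unique up to isomorphism within the class of even motives of \S\ref{section:even}. The isomorphisms themselves depend on choices, and we do not claim that they are given by a motivic Hall induction.

\subsubsection{Algebraic cycles on linear Hamiltonian reductions}

\begin{theorem}\label{theorem:linear}
Let $V$ be a symplectic representation of a reductive group $G$, with quadratic moment map $\mu$, and let $\chi$ be a character of $G$, possibly trivial. Then $\hc(\mu^{-1}(0)^{\chi\text{-}\mathrm{ss}}/G)$ is a direct sum of motives $\Q\tw{n}$. In particular, the cycle class map
\[
 \Chow_*^G(\mu^{-1}(0)^{\chi\text{-}\mathrm{ss}})_{\Q}\longrightarrow\HO^{\mathrm{BM},G}_{*}(\mu^{-1}(0)^{\chi\text{-}\mathrm{ss}},\Q)
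\]
is bijective.
\end{theorem}

This applies to the commuting stack of any reductive Lie algebra. The representation $V$ need not be of cotangent type.

\subsubsection{Purity for singular Hamiltonian varieties}
We say that a $G$-variety $X$ is \emph{projective over affine} if it has an equivariant closed embedding in $E\times\BP(E')$ for some representations $E,E'$ of $G$.

\begin{theorem}[= Lemma~\ref{lemma:examples} and Theorem~\ref{theorem:Hodge}]\label{theorem:singular}
Let $X$ be an irreducible Poisson variety with finitely many symplectic leaves. Assume that it has a Hamiltonian action of a connected reductive group $G$, with moment map $\mu$, and that it is projective over affine. Let $\pi\colon\mu^{-1}(0)/G\to\Spec\,\Gamma(X,\CO_X)^G$ be the natural map. Then $\pi_!(\IC_X|_{\mu^{-1}(0)})$ is a pure complex of mixed Hodge modules.
\end{theorem}

Varieties with symplectic singularities have finitely many leaves \cite{Kal}. For smooth affine $X$, Theorem~\ref{theorem:singular} is the purity theorem for Hamiltonian reductions of \cite{Hen}, of which we get a short new proof.

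\subsubsection{Strategy}
Let $\CB$ be the flag variety of $G$. The cohomology of the reduction of $X$ is a direct summand of that of the reduction of $X\times\Tan^*\CB$ (\S\ref{section:Springer}). On the latter space all stabilizers are solvable, and the line bundles on $\CB$ provide as many stability parameters as the rank of $G$. For a generic parameter, the centres of all the Kempf--Ness strata are Deligne--Mumford modulo a central torus, and the moment map equations are transverse along them (\S\ref{section:stratification}). Purity follows (\S\ref{section:purity}). For a representation, a Jordan decomposition argument shows that the resulting motives are Tate (\S\ref{section:linear}). Self-dual stacks are \'etale locally linear (\S\ref{section:local}), and the Tate property of stalks and costalks allows us to lift idempotents (\S\S\ref{section:even}--\ref{section:decomposition}).

\subsection{Connection to other works}
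The Hodge-theoretic shadows of Theorems~\ref{theorem:main} and \ref{theorem:integrality} are due to \cite{Dav,Hen,BDIKP,HK}. We use them only through \eqref{equation:integrality}, in the proof of Theorem~\ref{theorem:integrality}. For $\GL_n$-Higgs bundles of degree coprime to $n$, the purity of the motive is a theorem of Hoskins and Pepin Lehalleur \cite{HPL}.

Several ingredients have precedents. Adding flags with generic parameters is the idea behind the proof of the positivity of Kac polynomials in \cite{HLRV}. The interplay between self-duality and the weights along an unstable stratum is studied in \cite{HL20}. Section~\ref{section:linear} is a geometric version of the Fourier transform computations of Hausel and Wyss, see \cite{Wys}. The lifting argument of \S\ref{section:even} adapts the theory of parity sheaves \cite{JMW,EK} and of motivic intermediate extensions \cite{Wil,CDN} to infinite sums.

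\subsection{Notations and conventions}\label{subsection:conventions}
\begin{itemize}
\item Varieties, algebraic spaces and stacks are of finite type over $\BC$, and stacks have affine stabilizers. Quotient stacks are written $X/G$. Sheaves and motives on a derived stack are those on its truncation.

\item $\DM$ denotes rational motives with their six operations \cite{CD}, extended to stacks in \cite[Appendix A]{Kha}. For $p\colon\FX\to\pt$ we put $\hc(\FX)=p_!\Q$ and $\Chow_n(\FX,j)=\Hom(\hc(\FX),\Q\tw{-n}[-j])$. For quotient stacks these are the rational equivariant higher Chow groups, see \cite{AC}. For a torus $S$ of rank $s$, we have $\hc(\pt/S)=\bigoplus_{n\geq0}\mathrm{Sym}^n(X_*(S)_{\Q})\tw{n+s}$.

\item The Betti realization \cite{Ayo} is denoted by $\real$. It commutes with direct sums, $f^*$ and $f_!$, and on constructible objects with all six operations.

\item Constructible motives over a variety $Y$ carry the Chow weight structure \cite{Bon14,Heb}. The functors $f^*,f_!$ preserve weights $\leq0$, the functors $f_*,f^!$ preserve weights $\geq0$, and duality exchanges the two conditions. If $Y$ is smooth, $\Q_Y\tw{n}$ has weight zero. A \emph{Chow motive over $Y$} is an object of weight zero; for $Y=\pt$ this is the classical notion. Two such objects satisfy $\Hom(\CP,\CP'[1])=0$.

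\item For mixed Hodge modules on stacks we refer to \cite{Tub}. A complex is pure of weight $w$ if its $i$-th cohomology is pure of weight $w+i$ for all $i$. Equivariant complexes on $X$ are regarded as complexes on $X/G$, without shift.

\item We use the \emph{contraction principle} (\cite[Lemma 6]{Bra}, and \cite{SW} for motives). Let $a\colon\Gm\times A\to A$ be an action contracting an affine variety $A$ to a point $i\colon\pt\to A$. If $\CF$ is constructible and $a^*\CF\cong\mathrm{pr}^*\CF$, then $i^!\CF\cong p_!\CF$. In particular $p_!\CF$ is pure if $\CF$ is pure.
\end{itemize}

\section{Maps of moment type and the Springer resolution}\label{section:Springer}

In \S\S\ref{section:Springer}--\ref{section:purity}, $G$ is a connected reductive group with maximal torus $T$ and Weyl group $W$. Its flag variety $\CB$ has dimension $d$.

\subsection{Maps of moment type}
A vector field on a possibly singular variety is a derivation of its structure sheaf.

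\begin{definition}
Let $X$ be an irreducible $G$-variety. An equivariant map $\mu\colon X\to\Fg^*$ is \emph{of moment type} if the following conditions hold.
\begin{enumerate}
\item[(M1)] For each $x\in X$, every element of the annihilator $\Fg_x^{\perp}$ of the stabilizer $\Fg_x$ has the form $\rd_x\mu(v)$, for some vector field $v$ defined near $x$.
\item[(M2)] For each subtorus $S\subset G$, the map $X^S\to\Fs^*$ induced by $\mu$ takes finitely many values.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:examples}
The moment map of a Hamiltonian action on an irreducible Poisson variety with finitely many symplectic leaves is of moment type. If $\mu_1$ on $X_1$ and $\mu_2$ on $X_2$ are of moment type, then so is $\mu_1+\mu_2$ on $X_1\times X_2$.
\end{lemma}
\begin{proof}
Let $v_f$ be the Hamiltonian vector field of a function $f$ defined near $x$. Up to sign, $\rd_x\mu(v_f)$ is the image of $\rd_xf$ under the transpose of the action map $\Fg\to\Tan_xX$. The image of this transpose is $\Fg_x^{\perp}$, which gives (M1). When there are finitely many leaves, they are smooth locally closed subvarieties \cite{BG}. They are $G$-stable. If $Y$ is a leaf and $\xi\in\Fs$, the differential of $\langle\mu,\xi\rangle|_Y$ vanishes along the smooth variety $Y^S$. This gives (M2).

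For a product, (M2) is clear and (M1) follows from $\Fg_{x_1}^{\perp}+\Fg_{x_2}^{\perp}=(\Fg_{x_1}\cap\Fg_{x_2})^{\perp}$.
\end{proof}

\subsection{Adding a flag}
From now until the end of \S\ref{section:purity}, we fix an irreducible closed $G$-subvariety $X\subset E\times\BP(E')$ and a map of moment type $\mu\colon X\to\Fg^*$. Let $\sigma\colon\Tan^*\CB\to\Fg^*$ be the Springer map, which is a moment map. We put
\[
 \tilde X=X\times\Tan^*\CB,\qquad \tilde\mu=\mu+\sigma,\qquad \Xi=\tilde\mu^{-1}(0),\qquad A=\Spec\,\Gamma(X,\CO_X)^G.
\]
The map $\tilde\mu$ is of moment type, and $\Xi\cong\{(x,\Fb)\in X\times\CB\mid\mu(x)|_{\Fb}=0\}$ is projective over $X$. Let $\pi\colon\mu^{-1}(0)/G\to A$ and $\tilde\pi\colon\Xi/G\to A$ be the natural maps.

\begin{lemma}\label{lemma:summand}
Let $\CF$ be a motive or a complex of mixed Hodge modules on $X/G$. Then $\pi_!(\CF|_{\mu^{-1}(0)})\tw{-d}$ is a direct summand of $\tilde\pi_!(\CF|_{\Xi})$.
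\end{lemma}
\begin{proof}
We work $G$-equivariantly. Let $z\colon\CB\to\Tan^*\CB$ be the zero section and $\delta$ the constant sheaf on $\{0\}\subset\Fg^*$. The unit, Gysin, restriction and trace maps form a sequence
\[
 \delta\tw{-d}\to\sigma_*z_*\Q\tw{-d}\to\sigma_*\Q\to\sigma_*z_*\Q\to\delta\tw{-d}.
\]
Its composite is the Euler number $(-1)^d|W|$ of $\Tan^*\CB$, which is invertible in $\End(\delta)=\Q$. So $\delta\tw{-d}$ is a direct summand of $\sigma_*\Q=\sigma_!\Q$. We pull back by $-\mu$, tensor with $\CF$ and take the direct image with compact support to $A$. Base change and the projection formula give the lemma.
\end{proof}

\section{A generic Kempf--Ness stratification}\label{section:stratification}

\subsection{The stratification}
Fix a $W$-invariant positive definite rational form on $X_*(T)_{\Q}$. A rational cocharacter $\beta$ grades $\Fg$. Let $L_{\beta}\subset P_{\beta}$ be the Levi and parabolic subgroups with Lie algebras $\Fg_0\subset\Fg_{\geq0}$. We regard $\beta^{\vee}=(\beta,-)$ as a rational character of $L_{\beta}$.

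Let $\mathscr{L}$ be an ample $G$-linearized $\Q$-line bundle on $\tilde X$. Let $Z_{\beta}\subset\tilde X^{\beta}$ be the semistable locus for the action of $L_{\beta}$ linearized by $\mathscr{L}\otimes\beta^{\vee}$, and put
\[
 Y_{\beta}=\{y\in\tilde X\mid \lim_{t\to0}\beta(t)y\in Z_{\beta}\}.
\]
The Kempf--Ness theorem (\cite[\S\S12--13]{Kir}; see \cite[\S2.1]{HLb} for varieties projective over affine) provides a finite set $\mathbf{B}$ of rational cocharacters and a stratification
\begin{equation}\label{equation:KN}
 \tilde X=\bigsqcup_{\beta\in\mathbf{B}}G\times^{P_{\beta}}Y_{\beta}.
\end{equation}
The semistable locus, if nonempty, is the stratum $\beta=0$. Here and below, the strata of a stratification can be ordered so that the initial unions are open.

\subsection{Choice of the linearization}\label{subsection:generic}
Let $\Omega\subset X^*(T)$ consist of the roots, the nonzero weights of $E$ and the nonzero differences of weights of $E'$. We call \emph{flat} the neutral component of an intersection of kernels of elements of $\Omega$, including $T$ itself. There are finitely many flats. The variety $E\times\BP(E')\times\Fg^*\times\CB$ contains $\tilde X$ and is covered by representations of $T$ with weights in $\Omega\cup\{0\}$. Hence $T_z^{\circ}$ is a flat for all $z\in\tilde X$. Let $S_{\beta}$ be the smallest flat containing $\beta$. It is central in $L_{\beta}$ and acts trivially on $\tilde X^{\beta}$.

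For $\theta\in X^*(T)_{\Q}$, let $\CO(\theta)$ be the corresponding equivariant $\Q$-line bundle on $\CB$, and put $\mathscr{L}_{\theta}=\CO_X(1)\boxtimes\CO(\theta)$. This bundle is ample for $\theta$ in an open chamber. Let $S$ be a flat and $F$ a connected component of $\tilde X^S$. Every component of $\CB^S$ contains a $T$-fixed point, so $S$ acts on $\mathscr{L}_{\theta}|_F$ by a character $\chi_F+(w_F\theta)|_S$, where $\chi_F\in X^*(S)$ and $w_F\in W$ do not depend on $\theta$. Define $\beta_F(\theta)\in X_*(S)_{\Q}$ by
\[
 \beta_F(\theta)^{\vee}|_S+\chi_F+(w_F\theta)|_S=0 .
\]
The map $\theta\mapsto\beta_F(\theta)$ is affine and surjective. By avoiding finitely many affine hyperplanes, we may therefore fix an ample $\theta$ such that
\begin{equation}\label{equation:generic}
 S_{\beta_F(\theta)}=S\quad\text{for all pairs $(S,F)$.}
\end{equation}
We use the stratification \eqref{equation:KN} attached to $\mathscr{L}_{\theta}$.

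\begin{lemma}\label{lemma:stabilizers}
For $\beta\in\mathbf{B}$ and $z\in Z_{\beta}$, we have $\Fg_z\cap\Fg_{\leq0}=\Fs_{\beta}$.
\end{lemma}
\begin{proof}
By \eqref{equation:KN}, $G_z\subset P_{\beta}$. So we have to show that the stabilizer of $z$ in $L_{\beta}$, which contains $S_{\beta}$, has the same dimension as $S_{\beta}$. By semicontinuity we may assume that the $L_{\beta}$-orbit of $z$ is closed in $Z_{\beta}$. The neutral component $S$ of the stabilizer is then reductive. It fixes a point of $\CB$, so it is also solvable. Thus $S$ is a torus. After conjugating $z$ by $L_{\beta}$ we have $S=T_z^{\circ}$, which is a flat containing $\beta$.

Let $F$ be the component of $\tilde X^S$ through $z$. Since $z$ is semistable, $S$ acts trivially on the fibre of $\mathscr{L}_{\theta}\otimes\beta^{\vee}$ at $z$. This means that $\beta=\beta_F(\theta)$, and \eqref{equation:generic} gives $S=S_{\beta}$.
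\end{proof}

\subsection{Transversality along the strata}
Put $\Xi_{\beta}=\Xi\cap Z_{\beta}$.

\begin{proposition}\label{proposition:transversality}
For $\beta\in\mathbf{B}$, there is an $L_{\beta}$-stable locally closed subvariety $X_{\beta}\subset\tilde X$ with the following properties.
\begin{enumerate}
\item Near each point of $X_{\beta}$, the pair $(\tilde X,X_{\beta})$ is analytically isomorphic to $(X_{\beta}\times\BC^r,X_{\beta}\times\{0\})$, for a fixed $r$.
\item $\Xi_{\beta}$ is open in the $\beta$-fixed locus of $X_{\beta}$, and its attracting set in $X_{\beta}$ is $\Xi\cap Y_{\beta}$.
\end{enumerate}
Moreover, $\Xi_{\beta}$ has a good quotient $\Xi_{\beta}\cms L_{\beta}$, which is projective over $A$.
\end{proposition}
\begin{proof}
Let $\Fm$ be an $L_{\beta}$-stable complement of $\Fs_{\beta}$ in $\Fg_{\leq0}$, of dimension $r$. Let $\nu\colon\tilde X\to\Fm^*$ be the restriction of $\tilde\mu$ to $\Fm$. The set $U$ of points at which $\rd\nu$ maps the local vector fields onto $\Fm^*$ is open and $L_{\beta}$-stable. For $z\in Z_{\beta}$, Lemma~\ref{lemma:stabilizers} gives $\Fg_z\cap\Fm=0$, so that $\Fg_z^{\perp}\to\Fm^*$ is surjective. By (M1), $U$ contains $Z_{\beta}$. Being open and $\beta$-stable, it contains $Y_{\beta}$. We put $X_{\beta}=U\cap\nu^{-1}(0)$.

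Near a point of $X_{\beta}$, choose vector fields $v_1,\dots,v_r$ with $v_i(\nu_j)=\delta_{ij}$. They have local holomorphic flows, since they extend to a smooth ambient space as vector fields preserving the ideal of $\tilde X$. The map $(x,t)\mapsto\exp(t_1v_1)\cdots\exp(t_rv_r)x$ is a local isomorphism from $X_{\beta}\times\BC^r$ to $\tilde X$: its inverse is obtained by flowing backwards for the times $\nu_i$. This proves (1).

Let $y\in Y_{\beta}$, with limit $z$. By equivariance, $\tilde\mu(y)$ vanishes on $\Fg_{>0}$ and agrees with $\tilde\mu(z)$ on $\Fg_0$. Hence $y\in\Xi$ if and only if $y\in X_{\beta}$ and $\tilde\mu(z)|_{\Fs_{\beta}}=0$. By (M2), the last condition is open and closed in $z\in Z_{\beta}$. This proves (2).

Let $X_a=\Spec\,\Gamma(X,\CO_X)$. The variety $\Xi_{\beta}$ is the semistable locus of $\Xi^{\beta}$, which is projective over $X_a^{\beta}$. So it has a good quotient, projective over $X_a^{\beta}\cms L_{\beta}$. The latter is finite over $X_a\cms G=A$ by Luna's finiteness theorem \cite{Lun}.
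\end{proof}

Let $q_{\beta}\colon(\Xi\cap Y_{\beta})/L_{\beta}\to\Xi_{\beta}/L_{\beta}$ be the limit map, and $\pi_{\beta}\colon\Xi_{\beta}/L_{\beta}\to A$ the natural map. The strata of $\Xi/G$ are the stacks $(\Xi\cap Y_{\beta})/P_{\beta}$. The source of $q_{\beta}$ is an affine space bundle of rank $u_{\beta}=\dim P_{\beta}/L_{\beta}$ over the stratum. By localization, for any $\CF$ on $X/G$, the object $\tilde\pi_!(\CF|_{\Xi})$ is an iterated extension of the objects
\begin{equation}\label{equation:pieces}
 (\pi_{\beta})_!(q_{\beta})_!(\CF|_{\Xi\cap Y_{\beta}})\tw{u_{\beta}},\qquad\beta\in\mathbf{B}.
\end{equation}

\section{Purity for Hamiltonian reductions}\label{section:purity}

\subsection{Singular varieties}

\begin{theorem}\label{theorem:Hodge}
For any map of moment type $\mu\colon X\to\Fg^*$ with $X$ projective over affine, the complex of mixed Hodge modules $\pi_!(\IC_X|_{\mu^{-1}(0)})$ is pure of weight $\dim X$.
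\end{theorem}
\begin{proof}
By Lemma~\ref{lemma:summand}, it suffices to treat the objects \eqref{equation:pieces} for $\CF=\IC_X$. The pullback of $\IC_X$ to $\tilde X$ is $\IC_{\tilde X}[-2d]$. By Proposition~\ref{proposition:transversality}(1), the complex underlying $\IC_{\tilde X}|_{X_{\beta}}[-r]$ is the intersection complex of $X_{\beta}$. This mixed Hodge module is thus the intermediate extension of its restriction to the smooth locus, where it is constant. Hence the pullback of $\IC_X$ to $X_{\beta}$ is $\IC_{X_{\beta}}[r-2d]$, which is pure of weight $\dim X$.

By Proposition~\ref{proposition:transversality}(2), $(q_{\beta})_!(\IC_X|_{\Xi\cap Y_{\beta}})$ is the hyperbolic restriction of this complex, restricted to the open set $\Xi_{\beta}$. Braden's theorem \cite{Bra,DG} identifies hyperbolic restriction, a composite of functors $f^*,f_!$, with a composite of functors $f^!,f_*$. So it preserves purity and the weight. The direct image by a good moduli space map of a stack with affine diagonal does so too \cite[Theorem 1.1]{Kin}, and by duality so does the direct image with compact support. Finally, $\Xi_{\beta}\cms L_{\beta}\to A$ is projective.
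\end{proof}

\begin{corollary}
Assume moreover that a $\Gm$-action on $X$ commutes with $G$, preserves $\mu^{-1}(0)$ and contracts $A$ to a point. Then $\HO^*_{\mathrm c}(\mu^{-1}(0)/G,\IC_X)$ is pure.
\end{corollary}
\begin{proof}
Apply the contraction principle to the cohomology objects of $\pi_!(\IC_X|_{\mu^{-1}(0)})$.
\end{proof}

\begin{remark}
Theorem~\ref{theorem:singular} fails for general Poisson varieties. Let $\Gm$ act trivially on $\BC^2$ with the zero bracket. Then $\mu=xy$ is a moment map, and the constant sheaf on $\{xy=0\}$ is not pure.
\end{remark}

\subsection{Smooth varieties}

\begin{theorem}\label{theorem:orbifolds}
Assume that $X$ is smooth. There are finitely many smooth connected Deligne--Mumford stacks $\FY_c$ with proper maps $\rho_c\colon\FY_c\to A$, tori $S_c$ and integers $a_c$, such that
\begin{equation}\label{equation:orbifolds}
 \tilde\pi_!\Q\cong\bigoplus_c\CP_c\otimes\hc(\pt/S_c)\tw{a_c},\qquad\text{where }\CP_c=(\rho_c)_!\Q .
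\end{equation}
Each $\CP_c$ is a Chow motive over $A$. Its Verdier dual is $\CP_c\tw{\dim\FY_c}$, and $\real\CP_c$ is a sum of shifted simple perverse sheaves. The motive $\pi_!\Q\tw{-d}$ is a direct summand of \eqref{equation:orbifolds}.
\end{theorem}
\begin{proof}
By Proposition~\ref{proposition:transversality}, $X_{\beta}$ is smooth. Hence $\Xi_{\beta}$ is smooth and $q_{\beta}$ is an affine space bundle \cite{BB}. Choose a connected normal subgroup $L'\subset L_{\beta}$ such that $L'\times S_{\beta}\to L_{\beta}$ is an isogeny. The map $\Xi_{\beta}/L'\times\pt/S_{\beta}\to\Xi_{\beta}/L_{\beta}$ is a gerbe under a finite group, so it sends $\Q$ to $\Q$. By Lemma~\ref{lemma:stabilizers}, $L'$ acts on $\Xi_{\beta}$ with finite stabilizers. Thus $\Xi_{\beta}/L'$ is a smooth Deligne--Mumford stack with coarse space $\Xi_{\beta}\cms L_{\beta}$. We let the $\FY_c$ be the connected components of these stacks. Then the objects \eqref{equation:pieces} for $\CF=\Q$ are sums of terms of \eqref{equation:orbifolds}.

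The coarse space map $\gamma\colon\FY_c\to Y_c$ is \'etale locally the quotient map by a finite group, so $\gamma_!\Q\cong\Q\cong\gamma_*\Q$. As $\FY_c$ is smooth, the dual of $\Q_{Y_c}$ is $\Q_{Y_c}\tw{\dim\FY_c}$. Since $Y_c\to A$ is projective, $\CP_c$ has the stated dual. It has weights $\leq0$, hence weight zero. Its realization is semisimple by the decomposition theorem \cite{BBD}.

The $\CP_c$ are compact and $\Hom(\CP_c,\CP_{c'}\tw{n}[1])=0$. So the iterated extension splits, which gives \eqref{equation:orbifolds}. The last assertion is Lemma~\ref{lemma:summand}.
\end{proof}

\section{Motives of linear Hamiltonian reductions}\label{section:linear}

A \emph{linear model} consists of a reductive group $G$, possibly disconnected, and a representation $V$ with an invariant alternating form $\omega$ on whose kernel $G^{\circ}$ acts trivially. We put $\langle\mu(v),\xi\rangle=\frac12\omega(\xi v,v)$. As a representation of $G^{\circ}$, the space $V$ is the sum of a trivial representation and a symplectic one. So $\mu$ is of moment type for $G^{\circ}$.

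\subsection{Tate stacks}
We call a stack $\FX$ \emph{Tate} if $\hc(\FX)$ lies in the smallest stable subcategory of $\DM(\pt)$ which contains all $\Q(n)$ and is closed under colimits. If two of $\FX$, an open substack and its complement are Tate, so is the third. Products of Tate stacks are Tate. An affine space bundle is Tate if and only if its base is. In particular, linear algebraic groups, complements of hyperplane arrangements and level sets $\{q=1\}$ of quadratic forms are Tate. Springer fibres of connected reductive groups are Tate by \cite[Theorem 1.1]{Ebe}, which builds on \cite{DLP}.

If a linear algebraic group $H$ acts on a Tate variety $Y$, then $Y/H$ is Tate. Indeed, by smooth descent along $Y\to Y/H$, the motive $\hc(Y/H)$ is a colimit of twists of the motives $\hc(Y\times H^n)$.

\begin{proposition}\label{proposition:Tate}
For a linear model with $G$ connected and $X=V$, the stack $\Xi/G$ is Tate.
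\end{proposition}
\begin{proof}
Let $B\supset T$ be a Borel subgroup, with $\Fb=\Ft\oplus\Fn$. Then $\Xi/G=N/B$, where $N=\{v\mid\mu(v)|_{\Fb}=0\}$. The variety
\[
 Q=\{(\xi,v)\in\Fb\times V\mid\langle\mu(v),\xi\rangle=1\}
\]
is an affine space bundle over $V\smallsetminus N$. So it suffices to show that $Q/B$ is Tate.

Consider the flats of \S\ref{subsection:generic}, with $E=V$. For a flat $S$, let $\Fs^{\mathrm{reg}}\subset\Fs$ be the complement of the kernels of those $\alpha\in\Omega$ which are nonzero on $\Fs$. These sets stratify $\Ft$. Put $L=Z_G(S)$, $B_L=B\cap L$ and $\Fn_L=\Fn\cap\Fl$. For $s\in\Fs^{\mathrm{reg}}$, the semisimple part of an element of $s+\Fn$ is $B$-conjugate to $s$, and the centralizer of $s$ in $B$ is $B_L$. Hence the map
\[
 B\times^{B_L}(\Fs^{\mathrm{reg}}+\Fn_L)\to\Fs^{\mathrm{reg}}+\Fn
\]
is bijective. It is an isomorphism, both sides being smooth and connected. Therefore $Q/B$ is stratified by the stacks
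\[
 \{(s,n,v)\in\Fs^{\mathrm{reg}}\times\Fn_L\times V\mid\langle\mu(v),s+n\rangle=1\}/B_L .
\]

A generic cocharacter of $S$ gives an $L$-stable decomposition $V=V_-\oplus V^S\oplus V_+$ according to the sign of the weights. For $v=v_-+v_0+v_+$ we have
\[
 \langle\mu(v),s+n\rangle=\tfrac12\omega(nv_0,v_0)+\omega((s+n)v_+,v_-).
\]
The operator $s+n$ is invertible on $V_+$, since $s$ is invertible there and commutes with the nilpotent operator $n$. The equivariant substitution $v_+\mapsto(s+n)v_+$ turns the equation into $q_n(v)=1$, where
\[
 q_n(v)=\tfrac12\omega(nv_0,v_0)+\omega(v_+,v_-).
\]
This no longer involves $s$. So our stratum is the product of $\Fs^{\mathrm{reg}}$ with
\[
 \{(n,v)\in\Fn_L\times V\mid q_n(v)=1\}/B_L\cong\{(e,\Fb',v)\mid e\in\Fb',\ q_e(v)=1\}/L ,
\]
where $e\in\Fl$ is nilpotent and $\Fb'$ is a Borel subalgebra of $\Fl$. We stratify further by the finitely many nilpotent orbits of $L$. The piece attached to the orbit of $e$ is the quotient by $Z_L(e)$ of the product of a Springer fibre with $\{q_e=1\}$. It is Tate.
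\end{proof}

\subsection{Stalks and costalks at the origin}
We call \emph{pure Tate} a motive of the form $\bigoplus_{n\geq n_0}\Q\tw{n}^{\oplus b_n}$ with all $b_n$ finite. Since $\Hom(\Q\tw{m},\Q\tw{n})$ is $\Q$ for $m=n$ and zero otherwise, a direct summand of a pure Tate motive is pure Tate.

\begin{proposition}\label{proposition:origin}
Consider a linear model, with $\pi\colon\mu^{-1}(0)/G\to V\cms G$, and let $i$ be the inclusion of the origin in $V\cms G$. Then $\hc(\mu^{-1}(0)/G)$, $i^*\pi_!\Q$ and $i^!\pi_!\Q$ are pure Tate. Moreover $\real\pi_!\Q$ is a sum of shifted simple perverse sheaves.
\end{proposition}
\begin{proof}
The map $\mu^{-1}(0)/G^{\circ}\to\mu^{-1}(0)/G$ is finite \'etale, so $\Q$ is a summand of the direct image of $\Q$. The map $V\cms G^{\circ}\to V\cms G$ is finite, with a single point over the origin. We may thus assume that $G$ is connected. By Theorem~\ref{theorem:orbifolds}, it remains to show that $p_!\CP_c$, $i^!\CP_c$ and $i^*\CP_c$ are pure Tate.

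Let $\Gm$ scale $V$ with weight one and the fibres of $\Tan^*\CB$ with weight two. This action commutes with $G$ and preserves $\Xi$ and $\mathscr{L}_{\theta}$, so the maps $\rho_c$ are equivariant. By the contraction principle, $i^!\CP_c\cong p_!\CP_c$ has weight zero. By \eqref{equation:orbifolds}, a twist of this compact motive is a summand of $\hc(\Xi/G)$. By Proposition~\ref{proposition:Tate}, it therefore lies in the thick subcategory generated by the $\Q(n)$.

This subcategory has a weight structure whose heart consists of the finite sums of motives $\Q\tw{n}$ \cite[Theorem 4.3.2]{Bon10}. Its inclusion in constructible motives is fully faithful and weight-exact, so it detects weight zero by orthogonality. Hence $i^!\CP_c\cong p_!\CP_c$ is pure Tate. The same holds for $i^*\CP_c$ by the self-duality of $\CP_c$.
\end{proof}

\section{Linear local models for self-dual stacks}\label{section:local}

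Let $\FM$ be a self-dual stack and $x$ a closed point, with stabilizer $G$. Halpern-Leistner \cite[Theorem 4.2.3]{HL20} constructs a smooth affine $G$-variety $X$ with a fixed point $\tilde x$, a \emph{weak moment map} $\mu\colon X\to\Fg^*$ vanishing at $\tilde x$, and a strongly \'etale map $\mu^{-1}(0)/G\to\FM$ sending $\tilde x$ to $x$. The condition on the equivariant map $\mu$ is as follows. On the scheme $\mu^{-1}(0)$, the map $\rd\mu\colon\CO\otimes\Fg\to\Tan^*X$ agrees with the action map $\CO\otimes\Fg\to\Tan X$, up to equivariant isomorphisms of the sources and of the targets. We need a quadratic model instead.

\begin{proposition}\label{proposition:local}
There are a linear model $(G,V,\omega)$, with quadratic map $\mu_2$, and pointed \'etale maps
\[
 (\CM,\pi(x))\longleftarrow(\CM',x')\longrightarrow(\mu_2^{-1}(0)\cms G,0)
\]
from an affine scheme $\CM'$, such that the truncation of $\FM$ and the stack $\mu_2^{-1}(0)/G$ have isomorphic pullbacks to $\CM'$.
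\end{proposition}
\begin{proof}
Suppose that two pointed stacks with reductive stabilizer $G$ have compatibly isomorphic infinitesimal neighbourhoods. Then they have a common \'etale neighbourhood $\Spec(R)/G$ \cite[Theorem 4.19]{AHR}. By Luna's fundamental lemma \cite[Proposition 4.13]{AHR}, it is pulled back from both good moduli spaces after shrinking. So it suffices to linearize $\mu^{-1}(0)$ formally.

Identify equivariantly the completion of $X$ at $\tilde x$ with the completion $\hat V$ of $V=\Tan_{\tilde x}X$ at the origin. Let $I$ be the ideal generated by the components of $\mu$. The hypothesis reads
\begin{equation}\label{equation:weak}
 \langle\rd_v\mu(u),\xi\rangle\equiv b_v\bigl((\phi_v\xi)\cdot v,u\bigr)\pmod I\qquad(u\in V,\ \xi\in\Fg),
\end{equation}
where the nondegenerate bilinear form $b_v$ and the element $\phi_v\in\GL(\Fg)$ depend equivariantly on $v\in\hat V$. The existence of such $b$ and $\phi$ is preserved by equivariant automorphisms of $\hat V$. It is also preserved by $\mu\mapsto C\mu$ for equivariant $C\colon\hat V\to\GL(\Fg^*)$. So we may assume that $\phi_0=\mathrm{id}$.

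By \eqref{equation:weak}, $\mu$ has no linear term, and its quadratic term satisfies $\langle\rd_v\mu_2(u),\xi\rangle=b_0(\xi v,u)$. This expression is symmetric in $u$ and $v$. By invariance of $b_0$, we get $b_0(\xi v,u)=-b_0(u,\xi v)$. The decomposition $V=V^{G^{\circ}}\oplus\Fg V$ is orthogonal for $b_0$, so $b_0$ is symplectic on $\Fg V$. Extending it by zero, we obtain a linear model with quadratic map $\mu_2$.

Suppose that $\mu=\mu_2+h+O(k+1)$, where $h$ is homogeneous of degree $k\geq3$. Define an equivariant vector field $w$ by $b_0(u,w(v))=b_v(u,v)$ for all $u$. Putting $u=v$ in \eqref{equation:weak} gives
\[
 \rd_v\mu(v)=\phi_v^*\,\rd_v\mu_2(w)+C_1\mu,
\]
where $C_1\colon\hat V\to\End(\Fg^*)$ vanishes at $0$. By Euler's identity, the left-hand side is $2\mu+(k-2)h+O(k+1)$. Hence $\rd\mu_2(w)=C_2\mu+(k-2)h+O(k+1)$, with $C_2(0)=2$. In degree $k$ this reads
\[
 \rd\mu_2(w')=kh+C'\mu_2,
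\]
with $w'$ homogeneous of degree $k-1$ and $C'$ homogeneous of degree $k-2$. By the Reynolds operator we may take $C'$ equivariant. Then
\[
 \bigl(1+\tfrac1kC'(v)\bigr)\,\mu\bigl(v-\tfrac1kw'(v)\bigr)=\mu_2(v)+O(k+1).
\]
We iterate this step. The successive corrections converge in the adic topology, and give an equivariant automorphism of $\hat V$ taking $I$ to the ideal of $\mu_2$.
\end{proof}

\section{Even motives}\label{section:even}

\subsection{Smooth varieties}
Let $S$ be a smooth connected variety. An \emph{Artin motive} on $S$ is a direct summand of $f_*\Q$, with $f$ finite \'etale. If $A$ and $B$ are Artin motives, then $\Hom(A\tw{m},B\tw{n}[j])$ is a summand of the higher Chow group $\Chow^{n-m}(S',-j)$ of a finite \'etale cover $S'$ of $S$. It vanishes for $j>0$. For $j=0$ it vanishes unless $0\leq n-m\leq\dim S$. The case $m=n$ shows that $\real$ identifies Artin motives with the semisimple category of local systems with finite monodromy.

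We call a motive on $S$ \emph{split} if it has the form $\CA=\bigoplus_{n\geq n_0}A_n\tw{n}$, with $A_n$ Artin. Artin motives are compact, so
\begin{equation}\label{equation:vanishing}
 \Hom(\CA,\CA'[1])=0\quad\text{for $\CA,\CA'$ split.}
\end{equation}
A morphism $\varphi$ of split motives is a triangular matrix. We write $\gr\,\varphi$ for its diagonal part. It is compatible with composition, and it corresponds to the map induced by $\real\varphi$ on cohomology sheaves.

\begin{lemma}\label{lemma:split}
\begin{enumerate}
\item A composite of $\dim S+1$ morphisms of split motives with $\gr=0$ is zero. A morphism $\varphi$ is invertible if $\gr\,\varphi$ is.
\item A direct summand of a split motive is split.
\item A motive which becomes split on a finite \'etale cover of $S$ is split.
\end{enumerate}
\end{lemma}
\begin{proof}
The nonzero entries of the composite in (1) would raise the twist by more than $\dim S$. The second assertion of (1) follows. If $e$ is an idempotent and $e_0=\gr\,e$, then $u=ee_0+(1-e)(1-e_0)$ is invertible and $eu=ue_0$. This proves (2). For (3), note that $\CA$ is a summand of $f_*f^*\CA$.
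\end{proof}

\subsection{Algebraic spaces}
\begin{definition}
A motive $\CF$ on an algebraic space $Y$ is \emph{even} if $Y$ has a finite stratification by smooth connected varieties $i_S\colon S\to Y$ such that all the $i_S^*\CF$ and $i_S^!\CF$ are split.
\end{definition}

The condition persists on smooth refinements of the stratification. Direct summands of even motives are even. So are their direct images by finite maps, since a finite map is an \'etale cover over each stratum of a suitable stratification.

An even motive is a finite iterated extension of the motives $(i_S)_!i_S^*\CF$. The realizations of the summands $A_n\tw{n}$ sit in degrees tending to $-\infty$, and the functors $i_S^!$ have finite amplitude. So $\real\CF$ has constructible cohomology sheaves, and $\real$ commutes with $i_S^!$ on even motives. If $\real\CF$ is bounded, then $\CF$ is constructible.

Let $i\colon S\to Y$ be a closed stratum, with complement $j\colon U\to Y$. For even $\CF$ and $\CG$, localization and \eqref{equation:vanishing} give an exact sequence
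\begin{equation}\label{equation:exact}
 \Hom(i^*\CF,i^!\CG)\to\Hom(\CF,\CG)\to\Hom(j^*\CF,j^*\CG)\to0 .
\end{equation}
We call an even motive \emph{simple} if its realization is a shifted simple perverse sheaf.

\begin{lemma}\label{lemma:even}
\begin{enumerate}
\item A morphism of even motives is invertible if its realization is. The kernel of $\End(\CF)\to\End(\real\CF)$ is a nilpotent ideal for $\CF$ even.
\item Let $\CE$ and $\CE'$ be simple even motives whose realizations lie in the same perverse degree. Then $\Hom(\CE,\CE')\to\Hom(\real\CE,\real\CE')$ is surjective. In particular, a simple even motive is determined by its realization.
\item If $\CF$ is constructible and even, and $h\colon Y\to B$ is a proper map to a variety, then $h_*\CF$ is a Chow motive over $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion follows from Lemma~\ref{lemma:split}(1), applied on each stratum. By the same lemma, a composite of $\dim Y+1$ elements of the kernel vanishes on each stratum. If $j^*\varphi=0$, then $\varphi$ factors through $\CF\to i_*i^*\CF$, so $\varphi\psi=0$ whenever $i^*\psi=0$. We conclude by induction on the number of strata.

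(2) We may assume that $\real\CE\cong\real\CE'$, as the target is zero otherwise. Both motives vanish off the support of their realization, so we may assume that this support is $Y$. On the open stratum they are Artin motives with the same twist. A morphism of realizations therefore lifts over this stratum, and the lift extends to $Y$ by \eqref{equation:exact}. A morphism of intermediate extensions is determined by its restriction to the open stratum.

(3) The motive $h_!\CF=h_*\CF$ is an iterated extension of the $(hi_S)_!i_S^*\CF$, which have weights $\leq0$. It is also an iterated extension of the $(hi_S)_*i_S^!\CF$, which have weights $\geq0$.
\end{proof}

Every simple even motive is a twist $\CI(Z,\CL)\tw{n}$ of one with realization $\IC(Z,\CL)[-\dim Z]$, where $\CL$ is irreducible with finite monodromy. This fixes the notation of Theorem~\ref{theorem:main}.

\subsection{Lifting the decomposition theorem}

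\begin{proposition}\label{proposition:lifting}
Let $\CF$ be an even motive on $Y$. Assume that $\real\CF$ is \'etale locally a sum of shifted simple perverse sheaves. Then $\CF$ is a direct sum of simple even motives. In particular, among such motives, it is determined up to isomorphism by $\real\CF$.
\end{proposition}
\begin{proof}
We argue by induction on the number of strata. Let $i\colon S\to Y$ be a closed stratum, with complement $j\colon U\to Y$. Write $j^*\CF=\bigoplus_k\CE_k^U$, with $\CE_k^U$ simple. For a motive $\CG$, let $\tau_{\CG}\colon i^!\CG\to i^*\CG$ be the natural map.

\emph{Step 1: summands supported on $S$.} Artin motives form a semisimple category. So there are a split motive $\CC$, isomorphic to the image of $\gr\,\tau_{\CF}$, and diagonal maps $a\colon\CC\to i^!\CF$ and $b\colon i^*\CF\to\CC$, such that $\gr(b\tau_{\CF}a)=\mathrm{id}$. The composite of their adjoints $i_*\CC\to\CF\to i_*\CC$ is invertible by Lemma~\ref{lemma:split}. Hence $\CF=i_*\CC\oplus\CF'$, where $\CF'$ is even. Comparing ranks in each twist shows that $\gr\,\tau_{\CF'}=0$. Clearly $i_*\CC$ is a sum of simple even motives.

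\emph{Step 2: extension of the summands on $U$.} By \eqref{equation:exact}, the map $\End(\CF')\to\End(j^*\CF)$ is surjective. Its kernel consists of the endomorphisms induced by maps $\psi\colon i^*\CF'\to i^!\CF'$. The product of those induced by $\psi$ and $\psi'$ is induced by $\psi\tau_{\CF'}\psi'$. By Lemma~\ref{lemma:split}(1), the kernel is nilpotent. So the projector onto $\CE_k^U$ lifts to an idempotent of $\CF'$. Its image $\CE_k$ is even and restricts to $\CE_k^U$.

\'Etale locally, $\real\CF'$ and $\real\CE_k$ are sums of shifted simple perverse sheaves, being summands of $\real\CF$. None of these is supported on $S$, because $\real\tau_{\CF'}$ vanishes on cohomology sheaves. So the perverse cohomology sheaves of $\real\CF'$ and $\real\CE_k$ are intermediate extensions from $U$. In particular, $\CE_k$ is simple.

\emph{Step 3: the sum.} The map $u\colon\bigoplus_k\CE_k\to\CF'$ is invertible over $U$. In each perverse degree, $\real u$ induces a map of intermediate extensions which is invertible over $U$. Hence $\real u$ is invertible. It follows that $\bigoplus_ki^*\CE_k$ has finite rank in each twist and that its twists are bounded below. So it is split, and $\gr(i^*u)$ is invertible. By Lemma~\ref{lemma:split}(1), $i^*u$ is invertible, and so is $u$.

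The last assertion follows from Lemma~\ref{lemma:even}(2).
\end{proof}

\section{The motivic decomposition theorem and its applications}\label{section:decomposition}

\subsection{Evenness}

\begin{proposition}\label{proposition:evenness}
Let $\FM$ be a self-dual stack. Then $\pi_!\Q$ is even, and $\real\pi_!\Q$ is \'etale locally a sum of shifted simple perverse sheaves.
\end{proposition}
\begin{proof}
The second assertion follows from Propositions~\ref{proposition:local} and \ref{proposition:origin}. For the first, we use Noetherian induction. It suffices to show that each irreducible closed $Z\subset\CM$ has a smooth dense open subvariety $S$ on which $i_S^*\pi_!\Q$ and $i_S^!\pi_!\Q$ are split.

For $z\in\CM(\BC)$, let $G_z$ be the stabilizer of the closed point over $z$. Choose $z\in Z(\BC)$ such that $(\dim G_z,|\pi_0(G_z)|)$ is lexicographically minimal, and apply Proposition~\ref{proposition:local} at this point, with $G=G_z$. Let $Z'\subset\CM'$ be the preimage of $Z$. The stabilizers attached to the points of $Z'$ are isomorphic to subgroups of $G$. By minimality these subgroups equal $G$. So $Z'$ maps into the closed subvariety $V^G$ of $\mu_2^{-1}(0)\cms G$.

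The linear model is the product of $V^G$ with the linear model of a complement of $V^G$. By Proposition~\ref{proposition:origin} and smooth base change, the $*$- and $!$-restrictions of its motive $\pi_!\Q$ to $V^G$ are pullbacks of pure Tate motives from a point. Choose a smooth dense open subvariety $S\subset Z$ over which $Z'\to Z$ is a finite \'etale cover $S'\to S$. Since $S'$ and $V^G$ are smooth, the $*$- and $!$-pullbacks of these constant motives to $S'$ are split. We conclude by Lemma~\ref{lemma:split}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Propositions~\ref{proposition:evenness} and \ref{proposition:lifting} give the decomposition and (2). Each $Z_k$ is the closure of a stratum, on which the $k$-th summand contributes in twist $n_k$. This gives (1). Assertion (3) is Lemma~\ref{lemma:even}(3).

Let $Z$ be an irreducible component of $\CM$. Over a small dense open subset of $Z$, the top cohomology sheaf of $\real\pi_!\Q$ is the permutation local system on the top-dimensional irreducible components of the fibres of $\pi$. It has a constant summand, which proves (4).
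\end{proof}

\subsection{Halpern-Leistner's conjecture for motives}

\begin{proof}[Proof of Corollary~\ref{corollary:HL}]
If $\CM$ is proper, we apply Theorem~\ref{theorem:main} with $B=\pt$.

For Higgs bundles, the Hitchin map $h\colon\CM\to B$ is proper and equivariant for the scaling action of $\Gm$, which contracts $B$. Let $a\colon\Gm\times\CM\to\CM$ be the action and let $\CE$ be a simple summand of $\pi_!\Q$. The motives $a^*\CE$ and $\mathrm{pr}^*\CE$ are simple and even. Since $a^*\pi_!\Q\cong\mathrm{pr}^*\pi_!\Q$, Lemma~\ref{lemma:even}(2) gives $a^*\CE\cong\mathrm{pr}^*\CE'$ for some simple summand $\CE'$. Restricting to $\{1\}\times\CM$ shows that $\CE'\cong\CE$. So the contraction principle applies to the Chow motive $h_*\CE$, and $p_!\CE$ is a Chow motive. The statement on intersection cohomology follows from Theorem~\ref{theorem:main}(4) and Poincar\'e duality.
\end{proof}

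\subsection{Kirwan surjectivity}

\begin{proof}[Proof of Corollary~\ref{corollary:Kirwan}]
Put $\FZ=\FX\smallsetminus\FM$ and let $h\colon\CM\to B$ be the induced map. We show that $\Hom(f_!\Q_{\FZ},h_*\pi_!\Q[1])=0$, which splits the localization triangle. By Proposition~\ref{proposition:evenness}, $h_*\pi_!\Q$ is an iterated extension of motives $(hi_S)_*\CA$, where $\CA=\bigoplus_nA_n\tw{n}$ is split.

This direct sum is also a product. Indeed, for $Y$ smooth over $S$ and fixed $a,j$, the groups $\Chow^{n-a}(Y',j)$ of all finite \'etale covers $Y'$ of $Y$ vanish once $n>a+j+\dim Y$. So each compact generator of $\DM(S)$ maps nontrivially to only finitely many $A_n\tw{n}$.

By adjunction and base change, we are reduced to the vanishing of the groups $\Chow_m(\FZ\times_BS',-1)$, with $S'$ finite \'etale over $S$. A stack with affine stabilizers is stratified by quotient stacks \cite[Proposition 3.5.9]{Kre}, and quotient stacks have no higher Chow groups in negative degree. We conclude by localization.
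\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:linear}]
The semistable locus is the truncation of a self-dual stack whose good moduli space is projective over $V\cms G$. By Corollary~\ref{corollary:Kirwan}, its motive is a summand of $\hc(\mu^{-1}(0)/G)$, which is pure Tate by Proposition~\ref{proposition:origin}. For a pure Tate motive, $\real$ is bijective on morphisms to $\Q\tw{-n}$, and the realization has no odd cohomology. This is the assertion on the cycle class map.
\end{proof}

\subsection{Integrality}

\begin{proof}[Proof of Theorem~\ref{theorem:integrality}]
By Theorem~\ref{theorem:main} for $\FM_{\alpha}$, every simple summand of $\BPS_{\alpha}$ is the realization of a simple even motive. Let $\BPS_{\alpha}^{\mathrm{mot}}$ be the sum of these motives. As $g_{\alpha}$ is finite, $\CG=(g_{\alpha})_*\BPS^{\mathrm{mot}}_{\alpha}$ is even, and $\real\CG$ is a shifted semisimple perverse sheaf.

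By Proposition~\ref{proposition:lifting} and Lemma~\ref{lemma:even}, the map $\End(\CG)\to\End(\real\CG)$ is surjective with nilpotent kernel. The algebra $\Q[\Gamma_{\alpha}]$ is separable. Its homomorphism to $\End(\real\CG)$ therefore lifts to $\End(\CG)$, uniquely up to conjugation.

The right-hand side of the formula in Theorem~\ref{theorem:integrality} is now defined. It is an even motive. By \eqref{equation:integrality}, its realization is isomorphic to $\real\pi_!\Q$. Proposition~\ref{proposition:lifting} shows that it is isomorphic to $\pi_!\Q$.
\end{proof}

\begin{thebibliography}{BDIKP25}
\bibitem[AC23]{AC} D. Aranha, C. Chowdhury, \emph{The Chow weight structure for geometric motives of quotient stacks}, arXiv:2306.10557.
\bibitem[AHR20]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem[Ayo10]{Ayo} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
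\bibitem[BB73]{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).
\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BDIKP25]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u adurariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.
\bibitem[BG03]{BG} K. Brown, I. Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003).
\bibitem[Bon10]{Bon10} M. Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
\bibitem[Bon14]{Bon14} M. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, Int. Math. Res. Not. (2014).
\bibitem[Bra03]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
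\bibitem[CD19]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem[CDN20]{CDN} M. Cavicchi, F. D\'eglise, J. Nagel, \emph{Motivic decompositions of families with Tate fibers: smooth and singular cases}, arXiv:2007.11447.
\bibitem[CH00]{CH} A. Corti, M. Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math. J. 103 (2000).
\bibitem[Dav21]{Dav} B. Davison, \emph{Purity and 2-Calabi--Yau categories}, arXiv:2106.07692.
\bibitem[DG14]{DG} V. Drinfeld, D. Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups 19 (2014).
\bibitem[DLP88]{DLP} C. De Concini, G. Lusztig, C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Ebe18]{Ebe} J. N. Eberhardt, \emph{Springer motives}, arXiv:1812.04796.
\bibitem[EK16]{EK} J. N. Eberhardt, S. Kelly, \emph{Mixed motives and geometric representation theory in equal characteristic}, arXiv:1609.05956.
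\bibitem[H\'eb11]{Heb} D. H\'ebert, \emph{Structure de poids \`a la Bondarko sur les motifs de Beilinson}, Compos. Math. 147 (2011).
\bibitem[Hen24]{Hen} L. Hennecart, \emph{Cohomological integrality for symmetric quotient stacks}, arXiv:2408.15786.
\bibitem[HK25]{HK} L. Hennecart, T. Kinjo, \emph{The BPS decomposition theorem}, arXiv:2509.21298.
\bibitem[HL15a]{HLa} D. Halpern-Leistner, \emph{$\Theta$-stratifications, $\Theta$-reductive stacks, and applications}, in Algebraic Geometry: Salt Lake City 2015, Proc. Sympos. Pure Math. 97.
\bibitem[HL15b]{HLb} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[HL20]{HL20} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem[HLRV13]{HLRV} T. Hausel, E. Letellier, F. Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. 177 (2013).
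\bibitem[HPL19]{HPL} V. Hoskins, S. Pepin Lehalleur, \emph{On the Voevodsky motive of the moduli space of Higgs bundles on a curve}, arXiv:1910.04440.
\bibitem[JMW14]{JMW} D. Juteau, C. Mautner, G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Kal06]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Kha19]{Kha} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.
\bibitem[Kin24]{Kin} T. Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.
\bibitem[Kir84]{Kir} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.
\bibitem[Kre99]{Kre} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).
\bibitem[Lun75]{Lun} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
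\bibitem[SW18]{SW} W. Soergel, M. Wendt, \emph{Perverse motives and graded derived category $\mathcal{O}$}, J. Inst. Math. Jussieu 17 (2018).
\bibitem[Tub24]{Tub} S. Tubach, \emph{Mixed Hodge modules on stacks}, preprint, 2024.
\bibitem[Wil12]{Wil} J. Wildeshaus, \emph{Intermediate extension of Chow motives of Abelian type}, arXiv:1211.5327.
\bibitem[Wys16]{Wys} D. Wyss, \emph{Motivic classes of Nakajima quiver varieties}, arXiv:1603.03200.
\end{thebibliography}

\end{document}
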